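\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Schr\"odinger equations with dipole control input]{The Schr\"odinger equation with dipole control input: approximate controllability and its obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

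\begin{abstract}
We characterize the confining potentials on $\R^d$, of polynomial growth if $d\geq2$, for which the Schr\"odinger equation is approximately controllable in $L^2$ by a spatially uniform electric field. Controllability holds unless the potential is quadratic or its variables separate. On the line it also holds for every nonzero potential in a class of decaying potentials, in spite of the continuous spectrum. It fails for the hydrogen atom. The positive results rest on the Agrachev--Sarychev approach.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a quantum particle in $\R^d$ driven by a spatially uniform electric field:
\begin{equation}\label{eq}
\left\{\begin{array}{l}
i\partial_t\psi=\bigl(-\Delta+V(x)+u(t)\cdot x\bigr)\psi,\\
\psi(0,x)=\psi_0(x).
\end{array}\right.
\end{equation}
The control $u\colon[0,T]\to\R^d$ is piecewise constant. Except in Theorem~\ref{T3}, \emph{the potential $V\in L^2_{\rm loc}(\R^d)$ is real and bounded from below}. We write $\psi(T)=\cR_T(u)\psi_0$. The system is \emph{approximately controllable} if, for all unit vectors $\psi_0,\psi_1\in L^2$ and all $\varepsilon>0$, there are $T$ and $u$ such that $\|\cR_T(u)\psi_0-\psi_1\|<\varepsilon$.

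We ask which potentials have this property. Each of the following conditions rules it out:
\begin{itemize}
\item[(O1)] $V$ is a polynomial of degree at most two;
\item[(O2)] $V(\cdot+l)=V$ for some $l\neq0$;
\item[(O3)] $V(x)=V_1(x')+V_2(x'')$, where $x',x''$ are the components of $x$ in an orthogonal decomposition of $\R^d$ into two nonzero subspaces.
\end{itemize}
We show that there is no other obstruction for traps in any dimension, nor for decaying potentials on the line. In $\R^3$, dispersion creates a further one.

Equation \eqref{eq} is the dipole model of a particle in a laser field. In an accelerated frame \cite{H} it describes a particle in a rigidly moving well. Rouchon \cite{R} studied how controllability depends on the shape of the well, and the obstructions (O1) and (O2) go back to \cite{R,MR}. The infinite square well was treated by Beauchard \cite{B} and by Beauchard and Coron \cite{BC}.

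For operators with discrete spectrum, Chambrion, Mason, Sigalotti and Boscain \cite{CMSB} derived approximate controllability from nonresonance of the eigenvalues and nonvanishing of suitable coupling coefficients. Such conditions were weakened in \cite{BCCS} and shown to be generic in \cite{MS,N10}. They are hard to check for a given $V$, and they may fail when the spectrum is resonant. In the presence of continuous spectrum, the results of Mirrahimi \cite{M} and Chambrion \cite{C} concern transfers between bound states. More recently, Beauchard and Pozzoli \cite{BP1,BP2} obtained global approximate controllability on $\R^d$, even in small time, using control potentials that are not affine. See \cite{N26} for recent progress on tori. To our knowledge, no necessary and sufficient condition was known for \eqref{eq}, and no decaying potential was known to be controllable on the whole unit sphere.

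Our first result reads as follows.

\begin{theorem}[Traps]\label{T1}
Suppose that $-\Delta+V+u_0\cdot x$ has an orthonormal basis of eigenfunctions for some $u_0\in\R^d$. If $d\geq2$, suppose also that $V$ is a tempered distribution. Then the following are equivalent:
\begin{itemize}
\item[(i)] system \eqref{eq} is approximately controllable;
\item[(ii)] the propagators $\cR_T(u)$ are strongly dense in the unitary group of $L^2(\R^d)$;
\item[(iii)] none of {\rm(O1)--(O3)} holds.
\end{itemize}
\end{theorem}

\begin{remark}
The spectral assumption holds if $V+u_0\cdot x\to+\infty$ as $|x|\to\infty$. Thus harmonic oscillators are the only uncontrollable traps on the line. In particular, double wells, $x^2+\epsilon\cos x$ with $\epsilon\neq0$, and the Morse potential $(1-e^{-x})^2$ are controllable. In the plane, $|x|^4$ and $x_1^4+x_2^4+x_1x_2$ are controllable, while $x_1^4+x_2^4$ is not. In general the control time cannot be arbitrarily small {\rm\cite{BCT}}.
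\end{remark}

The proof starts from the scheme applied by Zhao \cite{Zh} to the Benjamin--Ono equation, which is Nersesyan's version \cite{N21} of the method of Agrachev and Sarychev \cite{AS}. One displaces the state by $\delta^{-1/2}\zeta$, lets it evolve for a time $\delta$, and undoes the displacement. As $\delta\to0$, a new direction appears that is quadratic in $\zeta$. One iterates until these directions saturate. For Schr\"odinger equations the displacement acts on the phase and the new direction is $|\nabla\zeta|^2$, as found by Duca and Nersesyan \cite{DN}. Translations can be produced in the same way \cite{DP,BP1}.

In \eqref{eq} the available phases are linear, so this iteration yields only constants. We therefore use the translates of $V$ as additional controls. They come with positive weights and with the Laplacian attached, so the main issues are to run the drift backwards and to prove saturation for an arbitrary $V$. In Theorem~\ref{T1} the first issue is settled by recurrence. For decaying potentials there is no recurrence, and we reverse the dispersion by an explicit construction.

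\begin{theorem}[Decaying potentials on the line]\label{T2}
Let $d=1$ and $V=V_s+V_l$, where $V_s\in L^1(\R)$, $V_l'\in L^1(\R)$ and $V_l(x)\to0$ as $|x|\to\infty$. If $V\neq0$, then the propagators $\cR_T(u)$ are strongly dense in the unitary group of $L^2(\R)$.
\end{theorem}

This covers finite square wells, the soft Coulomb potential $-(1+x^2)^{-1/2}$, and arbitrarily weak barriers with no bound state. The corresponding statement in three dimensions is false.

\begin{theorem}[Irreversible ionization]\label{T3}
Let $d=3$ and $V=-c/|x|+V_0$, with $c\in\R$ and $V_0\in L^2(\R^3)$ real. For all $\varepsilon,R>0$ there is a unit vector $\psi_0\in C_c^\infty(\R^3)$ such that
$$
\|\cR_T(u)\psi_0\|_{L^2(|x|<R)}<\varepsilon\quad\text{for all }T\text{ and }u.
$$
In particular, the hydrogen atom is not approximately controllable by a uniform field.
\end{theorem}

We do not treat traps of superpolynomial growth for $d\geq2$, decaying potentials for $d=2$, or general bounded potentials on the line.

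\medskip

Section~\ref{S2} recalls the Cauchy theory and defines the admissible directions. Section~\ref{S3} contains the asymptotic and saturating properties and the proof of Theorem~\ref{T1}. Theorems~\ref{T2} and~\ref{T3} are proved in Sections~\ref{S4} and~\ref{S5}.

\medskip

\noindent{\bf Notation.}
\begin{itemize}
\item $\|\cdot\|$ is the $L^2$-norm and $\cD=C_c^\infty(\R^d;\C)$.
\item $p=-i\nabla$, $H=-\Delta+V$ and $H(u)=H+u\cdot x$. Functions are identified with multiplication operators.
\item $e_\xi(x)=e^{i\xi\cdot x}$, and $\Gamma(f,g)=\nabla f\cdot\nabla g$, without complex conjugation.
\end{itemize}

\section{Cauchy problem and admissible directions}\label{S2}

We use two classical facts. First, $-\Delta+W$ is essentially self-adjoint on $\cD$ if $W\in L^2_{\rm loc}$ is real and $W\geq-C(1+|x|^2)$. For $d=3$ one may add a real $L^2$ function to $W$ \cite[Theorem X.38 and its corollary]{RS}. Hence $\cR_T(u)$ is well defined as a product of operators $e^{-it_kH(u_k)}$ with $t_k>0$. Second, if $A_n$ and $A$ are essentially self-adjoint on $\cD$, then \cite[Theorems VIII.21 and VIII.25]{RS}
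\begin{equation}\label{TK}
A_n\varphi\to A\varphi\ \text{ for all }\varphi\in\cD\quad\Longrightarrow\quad e^{iA_n}\to e^{iA}\ \text{ strongly}.
\end{equation}

Let $\cS$ be the strong closure, within the unitary group, of the set of all $\cR_T(u)$. Let $\cC$ be the strongly closed convex hull of $\cS$. Both are semigroups of contractions containing the identity. In the space of linear maps $\cD\to L^2$, with the topology of pointwise convergence, we set
$$
\cT=\overline{\{i\lambda(X-1);\ \lambda\geq0,\ X\in\cC\}},\qquad \cG=\cT\cap(-\cT).
$$
Finally, $\cB$ denotes the space of operators $A+iB$, where $A,B\in\cG$ are bounded and self-adjoint.

The cone $\cT$ plays the role of the saturate of Jurdjevic and Kupka \cite{JK}. The use of convex combinations is in the spirit of randomized product formulas \cite{Ca}.

\begin{proposition}\label{P}
\begin{itemize}
\item[(1)] $\cT$ is a closed convex cone. If $U^{\pm1}\in\cS$ and $U\cD=\cD$, then $U^{-1}\cT U\subset\cT$.
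\item[(2)] Let $A$ be essentially self-adjoint on $\cD$. Then $A\in\cT$ if and only if $e^{-itA}\in\cS$ for all $t\geq0$.
\item[(3)] $\cB$ is closed in the weak operator topology. It is stable under commutators, and under conjugation by any $U$ with $U^{\pm1}\in\cS$.
\end{itemize}
\end{proposition}

\begin{proof}[\bf Proof]
Part (1) holds because $\cC$ is a convex semigroup.

In (2), the ``if'' part follows by differentiating at $t=0$. Conversely, let a net $A_\iota=i\lambda_\iota(X_\iota-1)$ converge to $A$, and let $\tau>0$. Then
$$
(1+i\tau A_\iota)^{-1}=\sum_{n\geq0}\frac{(\tau\lambda_\iota)^n}{(1+\tau\lambda_\iota)^{n+1}}X_\iota^n\in\cC .
$$
For $\varphi\in\cD$ we therefore have
$$
\|(1+i\tau A_\iota)^{-1}(1+i\tau A)\varphi-\varphi\|\leq\tau\|(A-A_\iota)\varphi\|\to0 .
$$
Since $(1+i\tau A)\cD$ is dense, $(1+i\tau A)^{-1}\in\cC$. Hence $U:=e^{-itA}=\lim_n(1+itA/n)^{-n}$ belongs to $\cC$. Given unit vectors $\varphi_1,\dots,\varphi_m$, choose a convex combination $X=\sum_k\mu_kU_k$ of elements of $\cS$ with $\|(X-U)\varphi_j\|\leq\varepsilon$ for all $j$. As $U$ and the $U_k$ are unitary,
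$$
\sum_k\mu_k\sum_j\|(U_k-U)\varphi_j\|^2=2\sum_j{\rm Re}\langle(U-X)\varphi_j,U\varphi_j\rangle\leq2m\varepsilon .
$$
So one of the $U_k$ is close to $U$ on all the $\varphi_j$. This proves that $U\in\cS$.

For (3), the closed convex set $\cT$ is also closed under pointwise weak convergence, by the Hahn--Banach theorem. This gives the first assertion. For bounded self-adjoint $A,B\in\cG$, the expansion
$$
e^{-isA}e^{-isB}e^{isA}e^{isB}=1-s^2[A,B]+O(s^3),
$$
and the same one with $A$ and $B$ exchanged, give $i[A,B]\in\cG$. Stability under conjugation follows from (2).
\end{proof}

\section{Approximate controllability}\label{S3}

We first record the effect of large controls acting for short times.

\begin{lemma}\label{L1}
The operators $1,x_j,p_j$ belong to $\cG$. Moreover, $\cT$ contains $|\nabla\zeta|^2$ for every smooth real function $\zeta\in\cG$, and $-\Delta+V*m$ for every bounded, compactly supported probability density $m$. If $H\in\cG$, then these operators belong to $\cG$.
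\end{lemma}

\begin{proof}[\bf Proof]
We have $\delta H(\delta^{-1}u)=\delta H+u\cdot x\in\cT$. Letting $\delta\to0^+$ gives $x_j\in\cG$. If $\zeta\in\cG$ is smooth and real, Proposition~\ref{P} shows that $\cT$ contains
\begin{equation}\label{asym}
\delta\,e^{-i\delta^{-1/2}\zeta}He^{i\delta^{-1/2}\zeta}=\delta H+\delta^{1/2}(p\cdot\nabla\zeta+\nabla\zeta\cdot p)+|\nabla\zeta|^2,
\end{equation}
and hence its limit $|\nabla\zeta|^2$. In particular $1\in\cT$. Since $e^{-it}$ is periodic, $1\in\cG$.

Now take $\zeta=\pm x_j$ in \eqref{asym}, subtract $1$ and divide by $\delta^{1/2}$. In the limit we get $p_j\in\cG$. Thus translations belong to $\cS$, and $-\Delta+V(\cdot-a)\in\cT$ for all $a$. We may average in $a$, because $a\mapsto V(\cdot-a)$ is continuous in $L^2_{\rm loc}$. If $H\in\cG$, the same arguments apply to $-H$.
\end{proof}

A second asymptotic property produces bounded directions.

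\begin{lemma}\label{L2}
Let $A\in\cG$ be essentially self-adjoint on $\cD$. Let $W$ be a unitary operator with $W\cD=\cD$ such that, for all $n\in\Z$,
$$
W^n\in\cB,\qquad W^{-n}AW^n=A+nB+n^2c\quad\text{on }\cD .
$$
Here $B$ is a real linear combination of the $x_j$ and $p_j$, and $c\in\R\setminus\{0\}$. Then $e^{itB}\in\cB$ for all $t\in\R$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $tc\notin\pi\Z$ and $\delta=t/n$. By Proposition~\ref{P}, $\cB$ contains
$$
[W^{-n},e^{i\delta A}W^ne^{-i\delta A}]=e^{itnc}e^{i(tB+\delta A)}e^{-i\delta A}-e^{-itnc}e^{i\delta A}e^{i(tB-\delta A)} .
$$
By \eqref{TK}, the difference between this operator and $2i\sin(tnc)e^{itB}$ tends strongly to zero as $n\to\infty$. Since $\sin(tnc)$ does not tend to zero, $e^{itB}\in\cB$. The remaining values of $t$ follow by continuity.
\end{proof}

We turn to the saturating property. For another use of a Stone--Weierstrass argument in saturation, see \cite{BDP}.

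\begin{lemma}\label{L3}
Suppose that $H\in\cG$, that $V$ is tempered if $d\geq2$, and that none of {\rm(O1)--(O3)} holds. Then $\cS$ is the whole unitary group.
\end{lemma}

\begin{proof}[\bf Proof]
Let $\cM$ be the space of $f\in C^\infty(\R^d;\C)$ whose real and imaginary parts belong to $\cG$. Any smooth $L^2_{\rm loc}$-limit of elements of $\cM$ lies in $\cM$. By Lemma~\ref{L1} and polarization, $\cM$ is stable under $\Gamma$, translations, differentiation and complex conjugation. It contains the affine functions. It also contains $V*\partial_j\varphi$ for $\varphi\in\cD$, since for real $\varphi$ the function $\partial_j\varphi$ is a multiple of a difference of two probability densities. Define the closed symmetric set
$$
\cZ=\{\xi\in\R^d;\ e_\xi\in\cM\}.
$$

{\it Step 1: $\cZ\neq\{0\}$.} We distinguish three cases.

Suppose that $V$ is tempered and is not a polynomial. Choose $\xi\in\supp\widehat V$ and $j$ with $\xi_j\neq0$. If a compactly supported distribution $w$ annihilates $\cM$, then $\partial_jV*w(-\,\cdot)=0$. Taking Fourier transforms gives $\langle w,e_\xi\rangle=0$. By the Hahn--Banach theorem, $\xi\in\cZ$.

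Suppose that $V$ is a polynomial. It is bounded from below and (O1) fails, so its degree is at least four. Some derivative $f\in\cM$ of $V$ then has degree three. Let $f_3$ be its cubic part. Choose orthonormal coordinates in which $f_3$ attains its maximum $\mu>0$ on the unit sphere at $v=(1,0,\dots,0)$. The Hessian of $\partial_1f$ is the constant matrix $A=\nabla^2f_3(v)$. The first and second order conditions at the maximum give
$$
Av=6\mu v,\qquad A\leq3\mu\ \text{ on }v^\perp .
$$
So the projection onto $v$ is a polynomial in $A$ without constant term. We have $x\cdot Ax\in\cM$ and $\Gamma(x\cdot A^nx,x\cdot Ax)=4x\cdot A^{n+1}x$, whence $x_1^2\in\cM$. Consequently $x_1\partial_1$ preserves $\cM$, and a polynomial in this operator extracts the term $\mu x_1^3$ from $f$. Since $\Gamma(x_1^n,x_1^3)=3nx_1^{n+1}$, all powers of $x_1$ lie in $\cM$. Hence $e^{ix_1}\in\cM$.

Suppose finally that $d=1$ and $V$ is not a polynomial. By Schwartz's theorem \cite{S}, a closed translation-invariant subspace of $C^\infty(\R;\C)$ is the closed span of the functions $x^ne^{\lambda x}$ that it contains. Thus $\cM$ contains either all polynomials or some $e^{\lambda x}$ with $\lambda\neq0$. If $\lambda$ is imaginary, we are done. If $r=2\,{\rm Re}\,\lambda\neq0$, applying $\Gamma$ gives $e^{nrx}\in\cM$ for all $n\geq0$. Polynomials in $x$, or in $e^{rx}$, approximate $e^{ix}$ locally uniformly. This completes Step 1.

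{\it Step 2: an algebra of directions.} If $\xi\in\cZ$, then $\Z\xi\subset\cZ$, because $\Gamma(e_{n\xi},e_\xi)=-n|\xi|^2e_{(n+1)\xi}$. By Zorn's lemma there is a subgroup $Z\neq\{0\}$ of $\R^d$ that is maximal among the subgroups contained in $\cZ$. It is closed. Put
$$
F={\rm span}\,Z,\quad L=\{l;\ l\cdot Z\subset2\pi\Z\},\quad \cA=\{g;\ ge_\xi\in\cM\text{ for all }\xi\in Z\}.
$$
The space $\cA\subset\cM$ contains $e_\xi$ for $\xi\in Z$, and is stable under translations and conjugation.

Let $\eta\in Z\setminus\{0\}$ and $\tilde g\in\cA$, and suppose that $ge_{n\eta}\in\cM$ for all $n\geq1$. For $\xi\in Z$, the function $\Gamma(ge_{n\eta},\tilde ge_{\xi-n\eta})\in\cM$ is a quadratic polynomial in $n$, with leading coefficient $|\eta|^2g\tilde ge_\xi$. Hence $g\tilde g\in\cA$. Taking $g\in\cA$, we see that $\cA$ is an algebra. We may also take $\tilde g=1$ and $g=\eta\cdot\nabla f$ with $f\in\cM$, since $\Gamma(f,e_{n\eta})=inge_{n\eta}$. Thus $\eta\cdot\nabla f\in\cA$.

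Let $L'$ be the closed group of common periods of the elements of $\cA$. By translation invariance, $\cA$ separates two points unless their difference lies in $L'$. By the Stone--Weierstrass theorem, every continuous $L'$-periodic function is a locally uniform limit of elements of $\cA$. So the group $\{\xi;\ \xi\cdot L'\subset2\pi\Z\}$ lies in $\cZ$. It contains $Z$, hence equals $Z$, and $L'=L$ by duality. We conclude that
\begin{gather}
\eta\cdot\nabla f\text{ is $L$-periodic for all }f\in\cM,\ \eta\in F,\label{per1}\\
\text{every real $L$-periodic function in $L^2_{\rm loc}$ belongs to }\cG.\label{per2}
\end{gather}

{\it Step 3: structure of $V$.} Let $F_0$ be the largest subspace contained in $Z$, and let $F_1=F\cap F_0^\perp$. Then $Z=F_0\oplus\Lambda$ and $L=\Lambda^*\oplus F^\perp$, where $\Lambda$ and $\Lambda^*$ are lattices of full rank in $F_1$. Applying \eqref{per1} to $V*\partial_j\varphi$, we find that the distribution
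$$
\beta(\eta,l):=\eta\cdot\nabla V(\cdot+l)-\eta\cdot\nabla V,\qquad\eta\in F,\ l\in L,
$$
is a constant. It is linear in $\eta$, and additive and continuous in $l$. So it extends to a bilinear form on $F\times F_0^\perp$. This form is symmetric on $F_1\times F_1$, because
\begin{equation}\label{second}
V(\cdot+l+l')-V(\cdot+l)-V(\cdot+l')+V=\beta(l',l),\qquad l,l'\in\Lambda^*.
\end{equation}
Let $Q$ be the symmetric matrix whose bilinear form equals $\beta$ on $F\times F_0^\perp$, the scalar product on $F_0\times F_0$, and zero on $F^\perp\times F^\perp$. The derivatives of $V-\frac12x\cdot Qx$ along $F$ are $L$-periodic. Therefore
\begin{equation}\label{split}
V(x)=\tfrac12x\cdot Qx+V_1(x')+V_2(x''),\qquad x'\in F,\ x''\in F^\perp,
\end{equation}
where $V_1$ is the sum of a linear function and a $\Lambda^*$-periodic function. Averaging \eqref{split} over a ball in either variable shows that $V_1,V_2\in L^2_{\rm loc}$ and $V_2\geq-C(1+|x''|^2)$. By \eqref{per2}, $V_1\in\cG$. Hence the essentially self-adjoint operator
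$$
\tilde H=-\Delta+\tfrac12x\cdot Qx+V_2(x'')
$$
belongs to $\cG$.

{\it Step 4: completing the proof.} Let $\xi\in Z\setminus\{0\}$. Lemma~\ref{L2} with $A=H$ and $W=e_\xi$ gives
\begin{equation}\label{transl}
e^{it\xi\cdot p}\in\cB,\qquad t\in\R .
\end{equation}
If $\xi\cdot Q\xi\neq0$, we apply Lemma~\ref{L2} again, with $A=\tilde H$, $W=e^{-i\xi\cdot p}$, $B=Q\xi\cdot x$ and $c=\frac12\xi\cdot Q\xi$. It follows that $e_{tQ\xi}\in\cM$ for all $t$. By \eqref{per1} with $\eta=\xi$, these functions are $L$-periodic, so $\R Q\xi\subset Z$. In other words,
\begin{equation}\label{Qxi}
\xi\in Z,\quad\xi\cdot Q\xi\neq0\quad\Longrightarrow\quad Q\xi\in F_0 .
\end{equation}

As $\Lambda\perp F_0$, this forces $\xi\cdot Q\xi=0$ on $\Lambda$. By polarization, $\beta=0$ on $F_1\times F_1$. By \eqref{second}, for $l\in\Lambda^*$ and almost every $x$, the sequence $V(x+nl)$ is affine in $n\in\Z$. It is bounded from below, hence constant. Since (O2) fails, $F_1=\{0\}$, that is, $Z=F=F_0$.

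Now $\xi\cdot Q\xi=|\xi|^2$ on $F$, so \eqref{Qxi} gives $QF\subset F$. Then \eqref{split} separates the variables $x'$ and $x''$. Since (O3) fails, $Z=\R^d$.

By \eqref{transl}, $\cB$ now contains all $e^{ib\cdot x}$ and all $e^{ia\cdot p}$. Their commutator is $(1-e^{ia\cdot b})e^{ib\cdot x}e^{ia\cdot p}$, so by continuity $\cB$ contains all products $e^{ib\cdot x}e^{ia\cdot p}$. These span an irreducible $*$-algebra. By the bicommutant theorem, $\cB$ contains every bounded operator. Every unitary has the form $e^{-iA}$ with $A$ bounded and self-adjoint, and so belongs to $\cS$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Clearly (ii) implies (i).

Next, each obstruction contradicts (i). Under (O1), all propagators preserve the set of complex Gaussians. Under (O3), they preserve the set of products $\psi'(x')\psi''(x'')$. Neither set is dense. Under (O2), we have $e^{il\cdot p}H(u)e^{-il\cdot p}=H(u)+u\cdot l$, so the nonconstant function $|\langle e^{il\cdot p}\psi,\psi\rangle|$ on the unit sphere is conserved.

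Finally, assume (iii). We use the standard recurrence argument (see, e.g., \cite{BB}). Dirichlet's approximation theorem, applied to the eigenvalues of $H(u_0)$, gives times $s_n\to\infty$ with $e^{-is_nH(u_0)}\to1$ strongly. Hence
$$
e^{itH(u_0)}=\lim_{n\to\infty}e^{-i(s_n-t)H(u_0)}\in\cS,\qquad t\geq0 .
$$
So $H(u_0)\in\cG$, and $H\in\cG$ by Lemma~\ref{L1}. Lemma~\ref{L3} gives (ii).
\end{proof}

\section{Reversal of dispersion via moving gratings}\label{S4}

In this section $V\neq0$ satisfies the assumptions of Theorem~\ref{T2}, and our aim is to show that $H\in\cG$. After a long free flight, the momentum of a wave is determined by its position. We spread the potential into a weak grating that changes this momentum by a prescribed amount, as in Bragg diffraction. A weak grating suffices if it travels at almost the speed of the wave. After finitely many sweeps the wave is at rest, and the reversed control refocuses it.

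The assumptions imply that
\begin{equation}\label{ces}
h\sup_{a\in\R}\int_a^{a+1/h}|V|\,dx\to0\quad\text{as }h\to0^+ .
\end{equation}
In particular, $V$ is neither periodic nor a polynomial. Away from $k=0$, its Fourier transform is the continuous function
$$
\widehat V(k)=\int V_s(z)e^{-ikz}dz+\frac1{ik}\int V_l'(z)e^{-ikz}dz .
$$
Since $V$ is real and is not a polynomial, $\widehat V$ has no zero on some compact interval $J\subset(-\infty,0)$ with nonempty interior.

The derivative of $V*1_{[-R,R]}$ is $V(\cdot+R)-V(\cdot-R)$, which tends to zero in $L^1_{\rm loc}$. So there are constants $c_R$ such that
\begin{equation}\label{flat}
V*1_{[-R,R]}-c_R\to0\quad\text{locally uniformly as }R\to\infty .
\end{equation}
By Lemma~\ref{L1}, $p^2\in\cT$. By convexity, $p^2+V*m\in\cT$ for every bounded, compactly supported $m\geq0$ with $\int m\leq1$.

We pass to the variables $y=hx$, $\tau=ht$. Put $(D_h\psi)(y)=h^{-1/2}\psi(y/h)$, $\cS_h=D_h\cS D_h^{-1}$ and
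$$
(K_hm)(\tau,y)=\int V(z)m(\tau,y-hz)\,dz .
$$
Let $m\geq0$ be continuous and compactly supported in $[0,\tau_1]\times\R$, with $\int m\,dy\leq1$ for each $\tau$. Then the propagator over $[0,\tau_1]$ of
\begin{equation}\label{semi}
\mathcal L_h\Psi:=i\partial_\tau\Psi+h\partial_y^2\Psi-(K_hm)\Psi=0
\end{equation}
belongs to $\cS_h$. Indeed, in the original variables the potential is the convolution of $V$ with $hm(ht,h\,\cdot)$. It is continuous in time with values in $L^\infty$, so piecewise constant approximations of $m$ give propagators that converge in norm.

\begin{lemma}\label{L4}
Let $c(\tau,y)$ be smooth and compactly supported. Let $\Phi_h\to\Phi$ in $C^\infty$ near $\supp c$, where these functions are real and $\partial_y\Phi\neq0$. Then, uniformly in $(\tau,y)$,
$$
K_h(ce^{i\Phi_h/h})=c\,\widehat V(\partial_y\Phi)e^{i\Phi_h/h}+o(1).
$$
\end{lemma}

\begin{proof}[\bf Proof]
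For bounded $z$, the difference between $(ce^{i\Phi_h/h})(\tau,y-hz)$ and $(ce^{i\Phi_h/h}e^{-iz\partial_y\Phi})(\tau,y)$ tends uniformly to zero. This proves the assertion for any integrable kernel, in particular for $V_s$. With $c_h=c/(i\partial_y\Phi_h)$, an integration by parts turns the contribution of $V_l$ into
$$
\int V_l'(z)(c_he^{i\Phi_h/h})(\tau,y-hz)\,dz-h\int V_l(z)(\partial_yc_h\,e^{i\Phi_h/h})(\tau,y-hz)\,dz .
$$
The first term has an integrable kernel. The second tends uniformly to zero, because $z$ ranges over an interval of length $O(1/h)$ and $V_l$ vanishes at infinity.
\end{proof}

Fix $I=(-R,R)$. A \emph{beam} is a pair $(y_0,q_0)$ of smooth real functions on $\overline I$ with $y_0'>0$ and $q_0'\geq0$. It defines an isometry $E_h^{y_0,q_0}\colon L^2(I)\to L^2(\R)$ by
$$
(E_h^{y_0,q_0}f)(y_0(\alpha))=y_0'(\alpha)^{-1/2}f(\alpha)\exp\Bigl(\frac ih\int_0^\alpha q_0y_0'\Bigr),
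$$
with value zero outside $y_0(I)$.

\begin{lemma}\label{L5}
Let $(y_0,q_0)$ be a beam. Let $q_1$ be smooth on $\overline I$, with $q_1'\geq0$ and with $q_1-q_0$ taking values in the interior of $J$. Then there are a beam $(y_1,q_1)$ and operators $U_h\in\cS_h$ such that
$$
\lim_{h\to0^+}\|U_hE_h^{y_0,q_0}f-E_h^{y_1,q_1}f\|=0\quad\text{for all }f\in L^2(I).
$$
\end{lemma}

\begin{proof}[\bf Proof]
{\it Step 1: rays and front.} Let $N\geq1$ be a constant, to be chosen in terms of $V$ and $J$ only. Put $Y_0(\tau,\alpha)=y_0(\alpha)+2q_0(\alpha)\tau$, and solve the linear equation
$$
\sigma'=N(y_0'+2q_0'\sigma),\qquad\sigma(-R)=1 .
$$
Then $\sigma'>0$ on $\overline I$. The ray with label $\alpha$ will be deflected at time $\sigma(\alpha)$. Set
$$
Y_1(\tau,\alpha)=Y_0(\tau,\alpha)+2(q_1-q_0)(\alpha)\,(\tau-\sigma(\alpha)),
$$
and let $\tau_1=\sigma(R)+1$, $y_1=Y_1(\tau_1,\cdot)$. At $\tau=\sigma(\alpha)$ we have $Y_0=Y_1$ and
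\begin{equation}\label{jac}
\partial_\alpha Y_0=N^{-1}\sigma',\qquad\partial_\alpha Y_1=\bigl(N^{-1}+2|q_1-q_0|\bigr)\sigma' .
\end{equation}
Since $\partial_\tau\partial_\alpha Y_1=2q_1'\geq0$, there is $\ell_0\in(0,1)$ such that $\partial_\alpha Y_1>0$ whenever $\tau\geq\sigma(\alpha)-\ell_0$. In particular, $(y_1,q_1)$ is a beam.

The maps $(\tau,\alpha)\mapsto(\tau,Y_j(\tau,\alpha))$ are diffeomorphisms onto their images $\Omega_j$, when restricted to $[0,\tau_1]\times I$ for $j=0$ and to $\{\alpha\in I,\ \sigma(\alpha)-\ell_0<\tau\leq\tau_1\}$ for $j=1$. Indeed, the time slices of these sets are intervals. The method of characteristics gives solutions $S_j$ of
$$
\partial_\tau S_j+(\partial_yS_j)^2=0\ \text{ on }\Omega_j,\qquad\partial_yS_j(\tau,Y_j)=q_j,
$$
normalized by $S_0(0,y_0(0))=S_1(\tau_1,y_1(0))=0$. For $f\in C_c^\infty(I)$, define $A_j$ on $\Omega_j$ by $A_j(\tau,Y_j)=f(\alpha)(\partial_\alpha Y_j)^{-1/2}$. With $X_j=\partial_\tau+2\partial_yS_j\,\partial_y$, we have
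\begin{equation}\label{transport}
X_jA_j+(\partial_y^2S_j)A_j=0 .
\end{equation}

For $\tau\in\sigma(\overline I)$, let $r(\tau,y)=y-Y_0(\tau,\sigma^{-1}(\tau))$. We call $\{r=0\}$ the \emph{front}. Put $\nu_j=-X_jr$. The definition of $r$ is unchanged if $Y_0$ is replaced by $Y_1$, so $\nu_j=\partial_\alpha Y_j/\sigma'$ on the front. Hence, by \eqref{jac},
\begin{equation}\label{flux}
\nu_0=N^{-1},\quad\nu_1=N^{-1}+2|q_1-q_0|,\quad\sqrt{\nu_0}A_0=\sqrt{\nu_1}A_1\quad\text{on the front}.
\end{equation}

{\it Step 2: the grating.} Fix a compact interval $I'\subset I$ and consider $f$ supported in $I'$. Choose $\chi\in C_c^\infty(\sigma(I))$ with $0\leq\chi\leq1$ and $\chi=1$ near $\sigma(I')$. Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $\pi/2$ on $[1,\infty)$. For small $\ell>0$, put
$$
\Phi=S_1-S_0,\qquad\gamma=i\chi(\tau)\sqrt{\nu_0\nu_1}\,\ell^{-1}\theta'(-r/\ell).
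$$
Then $\supp\gamma$ is a compact subset of $\Omega_0\cap\Omega_1$, near which $\partial_y\Phi\in J$. By \eqref{flux}, $\int|\gamma|\,dy\leq C_1N^{-1/2}$ for small $\ell$, with $C_1$ depending only on $J$.

Choose a smooth function $g$ on $J$ with $|g\widehat V-1|\leq\ell$. Then $|g|\leq C_2:=2/\min_J|\widehat V|$. We fix $N\geq(4C_1C_2)^2$ and define the smooth functions
$$
c=\gamma\,g(\partial_y\Phi),\qquad\rho=2C_2|\gamma|,\qquad W_h=hK_h\rho .
$$
Keep $\ell$ fixed and let $h\to0$. By \eqref{ces}, $W_h$ and all its derivatives tend uniformly to zero. So the bicharacteristics of $\xi^2+W_h$, issued from $(y_0,q_0)$ at time $0$ or from $(y_1,q_1)$ at time $\tau_1$, converge in $C^\infty([0,\tau_1]\times\overline I)$ to the free ones. Near any given compact subset of $\Omega_j$, we obtain for small $h$ a solution of
\begin{equation}\label{eik}
\partial_\tau S_j^h+(\partial_yS_j^h)^2+W_h=0 .
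\end{equation}
These solutions satisfy $S_0^h=S_0$ at $\tau=0$, $S_1^h=S_1$ at $\tau=\tau_1$, and $S_j^h\to S_j$ in $C^\infty$. Set
$$
\Phi_h=S_1^h-S_0^h,\qquad m=\rho+2\,{\rm Re}\,(ce^{i\Phi_h/h}).
$$
Then $0\leq m\leq2\rho$ and $\int m\,dy\leq1$. Let $U_{h,\ell}\in\cS_h$ be the propagator of \eqref{semi}. Lemma~\ref{L4} gives
\begin{equation}\label{pot}
K_hm=h^{-1}W_h+\gamma e^{i\Phi_h/h}+\bar\gamma e^{-i\Phi_h/h}+O(1_{|r|\leq\ell})+o(1).
\end{equation}
Here and below, the constant in $O(1_{|r|\leq\ell})$ is independent of $\ell$ and $h$. The symbol $o(1)$ denotes a function tending uniformly to zero as $h\to0$, with $\ell$ fixed.

{\it Step 3: an approximate solution.} Let $\Theta=\theta(-r/\ell)$ for $\tau\in\sigma(\overline I)$, with $\Theta=0$ at earlier times and $\Theta=\pi/2$ at later times. For both $j$, the number $r(\tau,Y_j(\tau,\alpha))$ has the same sign as $\alpha-\sigma^{-1}(\tau)$ and comparable size. So along a ray with $\alpha\in I'$ we have $\Theta=0$ for $\tau\leq\sigma(\alpha)-C\ell$, and $\Theta=\pi/2$ for $\tau\geq\sigma(\alpha)+C\ell$. It follows that
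$$
a_0=A_0\cos\Theta,\qquad a_1=A_1\sin\Theta,
$$
extended by zero, are smooth and compactly supported in $\Omega_0$ and $\Omega_1$. Moreover, $\chi=1$ wherever these rays meet the layer $|r|\leq\ell$. The function
$$
\Psi=a_0e^{iS_0^h/h}+a_1e^{iS_1^h/h}
$$
equals $E_h^{y_0,q_0}f$ at $\tau=0$ and $E_h^{y_1,q_1}f$ at $\tau=\tau_1$.

For any smooth amplitude $a$ and phase $S$,
\begin{multline}\label{wkb}
e^{-iS/h}(i\partial_\tau+h\partial_y^2-h^{-1}W_h)(ae^{iS/h})\\
=-h^{-1}(S_\tau+S_y^2+W_h)a+i(a_\tau+2S_ya_y+S_{yy}a)+ha_{yy}.
\end{multline}
Combining this with \eqref{transport}, \eqref{eik} and \eqref{pot}, we get
\begin{align*}
\mathcal L_h\Psi={}&-\frac{i\theta'}{\ell}\sin\Theta\,(\nu_0A_0-\sqrt{\nu_0\nu_1}A_1)e^{iS_0^h/h}\\
&+\frac{i\theta'}{\ell}\cos\Theta\,(\nu_1A_1-\sqrt{\nu_0\nu_1}A_0)e^{iS_1^h/h}\\
&-\bar\gamma a_0e^{i(2S_0^h-S_1^h)/h}-\gamma a_1e^{i(2S_1^h-S_0^h)/h}+O(1_{|r|\leq\ell})+o(1),
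\end{align*}
where $\theta'=\theta'(-r/\ell)$. By \eqref{flux}, the two differences in parentheses vanish on the front. Hence the first two lines are $O(1_{|r|\leq\ell})$.

By \eqref{eik}, both phases $S=2S_0^h-S_1^h$ and $S=2S_1^h-S_0^h$ satisfy
$$
S_\tau+S_y^2+W_h=2(\partial_y\Phi_h)^2,
$$
which is bounded away from zero on $\supp\gamma$. We therefore set
$$
\tilde\Psi=\Psi-\frac{h}{2(\partial_y\Phi_h)^2}\Bigl(\bar\gamma a_0e^{i(2S_0^h-S_1^h)/h}+\gamma a_1e^{i(2S_1^h-S_0^h)/h}\Bigr).
$$
This function agrees with $\Psi$ at $\tau=0$ and $\tau=\tau_1$, and its support lies in a fixed compact set. By \eqref{pot} and \eqref{wkb}, $\mathcal L_h\tilde\Psi=O(1_{|r|\leq\ell})+o(1)$. Duhamel's formula yields
$$
\limsup_{h\to0^+}\|U_{h,\ell}E_h^{y_0,q_0}f-E_h^{y_1,q_1}f\|\leq C(f)\sqrt\ell .
$$
The operator $U_{h,\ell}$ depends on $I'$ but not on $f$, and $y_1$ depends on neither $I'$ nor $\ell$. A diagonal argument over a countable dense set of functions $f\in C_c^\infty(I)$ completes the proof.
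\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Let $\mathcal F$ be the unitary Fourier transform, and let $\mathcal F\varphi$ be supported in $I$. The large-time asymptotics of the free evolution \cite[Theorem IX.31]{RS} read
$$
\|D_he^{-ip^2/h}\varphi-e^{-i\pi/4}E_h^{y_0,q_0}\mathcal F\varphi\|\to0,\qquad y_0(\alpha)=2\alpha,\quad q_0(\alpha)=\alpha .
$$
Fix $k_0$ in the interior of $J$, and put $q_j(\alpha)=(1-j/n)\alpha+jk_0$ for $0\leq j\leq n$. If $n$ is large, Lemma~\ref{L5} applies successively to each pair $q_j,q_{j+1}$. The last momentum $q_n=nk_0$ is constant. Its phase can be removed by a scalar multiple of $e^{-ink_0x}$, which belongs to $\cS$. We obtain $U_h\in\cS$ such that $P_h=U_he^{-ip^2/h}$ satisfies
\begin{equation}\label{rest}
D_hP_h\varphi\to E\mathcal F\varphi,\qquad E:=E_h^{y_n,0}.
\end{equation}
The isometry $E$ is independent of $h$ and maps real functions to real functions.

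Let $U^\top$ denote the transpose of $U$ for the bilinear form $\int\varphi\tilde\varphi\,dx$. Since $H(u)$ is real, each $e^{-itH(u)}$ equals its transpose. Transposition reverses products and is strongly continuous on the unitary group, so $\cS^\top=\cS$. Hence, for $0\leq s\leq1/h$,
$$
G_h:=P_h^\top P_he^{isp^2}=P_h^\top U_he^{-i(1/h-s)p^2}\in\cS .
$$
Let $\Pi\varphi(x)=\varphi(-x)$. If $\mathcal F\varphi$ and $\mathcal F\tilde\varphi$ are supported in $I$, then \eqref{rest} gives
$$
\int(G_h\varphi)\tilde\varphi\,dx\to\int e^{is\xi^2}\mathcal F\varphi\,\mathcal F\tilde\varphi\,d\xi=\int(\Pi e^{isp^2}\varphi)\tilde\varphi\,dx .
$$
Take for $\tilde\varphi$ the complex conjugate of $\Pi e^{isp^2}\varphi$. As $G_h$ is unitary, we get $G_h\varphi\to\Pi e^{isp^2}\varphi$ in $L^2$. The interval $I$ is arbitrary, so $\Pi e^{isp^2}\in\cS$. Its square is $e^{2isp^2}$. We have proved that $-p^2\in\cT$.

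It follows that $V*m\in\cT$ for every bounded, compactly supported $m\geq0$. With $M=\sup m$, \eqref{flat} gives
$$
-V*m=\lim_{R\to\infty}\bigl(V*(M1_{[-R,R]}-m)-Mc_R\bigr)\in\cT .
$$
Letting $m$ run through an approximate identity, we get $-V\in\cT$. Thus $H\in\cG$. None of (O1)--(O3) holds, so Lemma~\ref{L3} applies.
\end{proof}

\section{Irreversible ionization in three dimensions}\label{S5}

We use a modified free evolution of Dollard type \cite{D}. The point is that its error does not depend on the control.

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Fix a unit vector $\varphi\in\cD$ and $t_0\geq1$. We shift time so that the evolution starts at $t_0$, from
$$
\psi_0(x)=(2t_0)^{-3/2}e^{i|x|^2/(4t_0)}\varphi(x/2t_0).
$$
Given $u$, let $\dot a=2b$, $\dot b=-u$ and $\dot\beta=-|b|^2$, with zero data at $t_0$. The isometric substitution $\psi(t,x)=e^{i(b\cdot x+\beta)}w(t,x-a)$ turns \eqref{eq} into
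\begin{equation}\label{KH}
i\partial_tw+\Delta w-V(x+a(t))w=0 .
\end{equation}
Let $\kappa$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $V_t(x)=-c\,\kappa(|x|/t^{4/5})/|x|$. Then, for $t\geq1$,
$$
\|V-V_t\|\leq Ct^{2/5},\qquad|\nabla V_t|\leq Ct^{-8/5},\qquad|\nabla^2V_t|\leq Ct^{-12/5}.
$$
Define
$$
\Theta(t,v)=\int_{t_0}^tV_s(2sv+a(s))\,ds,\qquad\tilde w(t,x)=(2t)^{-3/2}e^{i|x|^2/(4t)}(e^{-i\Theta}\varphi)(t,x/2t).
$$
We have $|\nabla_v\Theta|\leq Ct^{2/5}$ and $|\nabla_v^2\Theta|\leq Ct^{3/5}$, with constants independent of $a$ and $t_0$. The residual of $\tilde w$ in \eqref{KH} is
$$
(2t)^{-7/2}e^{i|x|^2/(4t)}\bigl(\Delta_v(e^{-i\Theta}\varphi)\bigr)(t,x/2t)-(V-V_t)(x+a(t))\,\tilde w .
$$
Its $L^2$-norm is at most $Ct^{-2}t^{4/5}+Ct^{2/5}t^{-3/2}\leq Ct^{-11/10}$.

Let $\tilde\psi$ correspond to $\tilde w$ under the substitution above. It is piecewise $C^1$ in time with values in $\cD$, and $\tilde\psi(t_0)=\psi_0$. Duhamel's formula for \eqref{eq} gives $\|\psi(t)-\tilde\psi(t)\|\leq Ct_0^{-1/10}$ for all $t\geq t_0$. Since $|\tilde\psi|\leq Ct_0^{-3/2}$,
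$$
\|\psi(t)\|_{L^2(|x|<R)}\leq Ct_0^{-1/10}+C(R/t_0)^{3/2},
$$
uniformly in $t$ and $u$. It remains to take $t_0$ large.
\end{proof}

\end{document}
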